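\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, fullpage, hyperref}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\ko}{\mathit{ko}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Ahat}{\widehat{A}}

\begin{document}
\pagestyle{plain}

\title{The signature of string manifolds}
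\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which integers are signatures of closed string manifolds, in every dimension. Using operations from topological modular forms to connective real $K$-theory, we prove that the signature is divisible by $32$ in dimensions $16k+12$. Bundles of Cayley planes show that, from dimension $16$ on, this and the classical congruences are the only restrictions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The first Pontryagin class of a spin vector bundle is twice a canonical class $\lambda\in H^4(-;\ZZ)$. A closed smooth spin manifold $M$ is called a \emph{string manifold} if $\lambda(M)=0$. Such manifolds carry fundamental classes in the theory $\tmf$ of topological modular forms \cite{AHR}, just as spin manifolds do in connective real $K$-theory $\ko$ \cite{ABS}. Every closed smooth $4$-connected manifold is an example.

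In dimensions divisible by $4$, every integer is the signature of an oriented manifold. For spin manifolds this fails. Rokhlin \cite{Rok} proved that the signature of a spin $4$-manifold is divisible by $16$, and Ochanine \cite{Och} extended this to all dimensions $8k+4$. Products of $\HP^2$ and a K3 surface show that there are no other restrictions. It is natural to ask for the corresponding theorem about string manifolds.

Our main result answers this question in all dimensions. The answer has period $16$ from dimension $16$ on, and it contains a new congruence in dimensions $16k+12$.

Several parts of the picture were known. In dimensions $8$ and $12$ the answer follows from the work of Kervaire and Milnor \cite{KM} on almost parallelizable manifolds. The Cayley plane $\OP^2$ is a string $16$-manifold of signature $1$. The Wu classes of a string manifold vanish in degrees not divisible by $8$ (see Hoekzema \cite{Hoe}), so the intersection form is even in dimensions $16k+8$, and the signature is divisible by $8$. Building on work of Mahowald and Hopkins \cite{MH}, Han and Huang \cite{HH} determined all the characteristic numbers of string $24$-manifolds, and showed in particular that signature $8$ occurs. This leaves the dimensions $16k+4$ and $16k+12$ with $k\geq1$. There the best general statement known to us was Ochanine's theorem, which does not use the string condition.

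Before stating the result we fix some notation. Disjoint union and reversal of orientation make the signatures of string $n$-manifolds into a subgroup of $\ZZ$. Let $s(n)\geq0$ be its generator. Of course $s(n)=0$ unless $4$ divides $n$.

\begin{thm}\label{thm:main}
We have $s(4)=0$, $s(8)=224$ and $s(12)=7936$. For every $k\geq1$,
$$s(16k)=1,\qquad s(16k+4)=16,\qquad s(16k+8)=8,\qquad s(16k+12)=32.$$
In particular, the signature of a string manifold of dimension $16k+12$ is divisible by $32$.
\end{thm}

\begin{remark}
The divisibility by $32$ is the main point. It applies to every closed smooth $4$-connected manifold of dimension $16k+12$, and it is best possible for $k\geq1$ even among $7$-connected ones (Corollary \ref{cor:connected}). It also constrains inertia groups (Corollary \ref{cor:inertia}).
\end{remark}

\begin{remark}
Here is the idea of the proof. Let $\Theta$ be the multiplicative class with characteristic series $z/\sinh z$. On a string manifold, $\Theta$ is $2$-integral, and the $L$-class is $\Theta^2$ up to terms that are highly divisible by $2$. We show that the component of $\Theta$ in degree $8j$ is, modulo $8$, the leading term of a class $\kappa_j\in\ko^{8j}(M)$, taken with $2$-adic coefficients. In dimension $16k+12$, the products $\kappa_i\kappa_j$ with $i+j=2k+1$ have even index. Since $2k+1$ is odd, no diagonal term $i=j$ occurs in $\Theta^2$, and this gains a factor of $2$. In dimension $16k+4$ there is a diagonal term. Integral lifts of Wu classes, of which the components of $\Theta$ are a variant, were studied for spin manifolds by Hopkins and Singer \cite{HS}.
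\end{remark}

\begin{remark}
For $n\geq16$ we realize $s(n)$ by disjoint unions of Cayley plane bundles. The Witten genus vanishes on these (see McTague \cite{McT}). Hence the Witten genus of a string manifold of dimension at least $16$ puts no restriction on its signature.
\end{remark}

Section \ref{sec:2} reviews the Thom classes that we use. In section \ref{sec:3} we write down explicit elements of $\ko_*\tmf$, and in section \ref{sec:4} we use them to describe the integral homology of $\tmf$. Section \ref{sec:5} computes the leading terms of certain operations $\tmf\to\Sigma^{8j}\ko$. The divisibility by $32$ is proved in section \ref{sec:6}. In section \ref{sec:7} we construct the examples and prove Theorem \ref{thm:main}, and section \ref{sec:8} contains the applications to highly connected manifolds. The appendix supplies the power series identities needed along the way.

\section{Thom classes and their characters}\label{sec:2}

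For a spectrum $E$ and a finite spectrum $Y$, rationalization gives a character map
$$\ch: E^*(Y)\longrightarrow H^*(Y;\pi_*E\otimes\QQ).$$
It is natural in $E$, and it is multiplicative if $E$ is a ring spectrum. We write the total Pontryagin class of a real vector bundle formally as $\prod(1+z_i^2)$, and call the $z_i$ its roots.

We have $\pi_*\ko\otimes\QQ=\QQ[t]$, where $t$ is the class of degree $4$ whose complexification is the square of the Bott class. The images of $\pi_0\ko$ and $\pi_4\ko$ are $\ZZ$ and $2\ZZ t$. Put
$$\sigma_0(z)=\frac{2\sinh(\sqrt t\,z/2)}{\sqrt t}\in\QQ[t][[z]].$$
A spin bundle has a Thom class $U^{\ko}$ in $\ko$-cohomology \cite{ABS}. Its character is the ordinary Thom class multiplied by $\prod\sigma_0(z_i)/z_i$. For a closed spin $n$-manifold $M$, let $\Ahat_t=\prod z_i/\sigma_0(z_i)$, formed with the roots of the tangent bundle. Pushing forward to a point shows that
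\begin{equation}\label{eq:index}
\langle\Ahat_t\ch(\kappa),[M]\rangle\in2\ZZ t\qquad\text{for all }\kappa\in\ko^{n-4}(M).
\end{equation}
The same holds with $\ZZ_2$ in place of $\ZZ$ if $\ko$ is replaced by its $2$-completion $\ko_2^\wedge$.

The ring $\pi_*\tmf\otimes\QQ$ is the ring of rational modular forms. We use as generators the first two Laurent coefficients of the Weierstrass function
$$\wp(z)=z^{-2}+az^2+bz^4+\cdots.$$
Thus $\pi_*\tmf\otimes\QQ=\QQ[a,b]$ with $|a|=8$ and $|b|=12$, and in the usual normalization $a=c_4/240$ and $b=-c_6/6048$. Let $\sigma(z)=z+O(z^5)\in\QQ[a,b][[z]]$ be the Weierstrass sigma function, so that $\wp=-(\log\sigma)''$. Ando, Hopkins and Rezk \cite{AHR} construct a map of ring spectra $M\mathrm{String}\to\tmf$ that induces the Witten genus. It follows that a string bundle has a Thom class $U^{\tmf}$ in $\tmf$-cohomology, whose character is the ordinary Thom class multiplied by $\prod\sigma(z_i)/z_i$.

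For a string manifold $M$, the normal bundle is a string bundle, and this multiplier is the \emph{Witten class}
\begin{equation}\label{eq:W}
W=\prod\frac{z_i}{\sigma(z_i)}=\sum_{i,l\geq0}W_{i,l}\,a^ib^l,\qquad W_{i,l}\in H^{8i+12l}(M;\QQ).
\end{equation}
The product is again over the roots of the tangent bundle.

\section{Some elements of $\ko_*\tmf$}\label{sec:3}

Let
$$R\subset\QQ_2[t,a,b]$$
be the image of the ring $\pi_*(\ko\wedge\tmf)\otimes\ZZ_2$ in its rationalization. The series $u=\sigma_0(z)^2=z^2+tz^4/12+\cdots$ is a coordinate on even power series, so there are unique elements $e_n\in\QQ[t,a,b]$, of degree $4n+4$, with
\begin{equation}\label{eq:en}
\wp(z)=\frac1u+\sum_{n\geq0}e_nu^n.
\end{equation}

\begin{prop}\label{prop:en}
For every $n\geq1$, the element $e_n$ lies in $R$.
\end{prop}

\begin{proof}
Let $Y=\HP^m\times\HP^m$ with $m\geq n$. Let $V_1$ and $V_2$ be the tautological quaternionic line bundles, regarded as real bundles of rank $4$ with roots $x_1,x_1$ and $x_2,x_2$. The real bundle $V_1\otimes_{\mathbb H}V_2$ has rank $4$ and roots $x_1+x_2$ and $x_1-x_2$. The virtual bundle
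$$\xi=V_1\otimes_{\mathbb H}V_2-V_1-V_2+\mathbb R^4$$
has rank $0$ and $p_1(\xi)=0$. As $Y$ is $3$-connected and $H^4(Y;\ZZ)$ is torsion free, $\xi$ is a string bundle.

Both $U^{\tmf}$ and $U^{\ko}$ give Thom classes for $\xi$ in $(\ko\wedge\tmf)$-cohomology. Hence $U^{\tmf}=\rho\,U^{\ko}$ for a unique $\rho\in(\ko\wedge\tmf)^0(Y)$. Up to sign, the Euler class of $V_i$ is a class $u_i\in\ko^4(Y)$ with character $\sigma_0(x_i)^2$. The monomials $u_1^iu_2^j$ with $i,j\leq m$ form a basis of $(\ko\wedge\tmf)^*(Y)$ over $\pi_*(\ko\wedge\tmf)$. So when $\ch(\rho)$ is expanded in the characters of these monomials, its coefficients lie in $R$.

We compute this expansion, writing $u_i$ also for its character. The addition formulas \eqref{eq:add} of the appendix give
$$\ch(\rho)=\frac{\sigma(x_1+x_2)\sigma(x_1-x_2)}{\sigma(x_1)^2\sigma(x_2)^2}\cdot\frac{\sigma_0(x_1)^2\sigma_0(x_2)^2}{\sigma_0(x_1+x_2)\sigma_0(x_1-x_2)}=\frac{\wp(x_2)-\wp(x_1)}{u_2^{-1}-u_1^{-1}}.$$
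Substituting \eqref{eq:en}, we find
\begin{equation}\label{eq:rho}
\ch(\rho)=1-\sum_{i,j\geq1}e_{i+j-1}\,u_1^iu_2^j.
\end{equation}
The coefficient of $u_1u_2^n$ is $-e_n$.
\end{proof}

We will use only three elements of $R$, and only modulo $t^2$. By Lemma \ref{lemma:series} of the appendix, they are
\begin{equation}\label{eq:three}
e_1\equiv a,\qquad e_2\equiv b-\frac{ta}{12},\qquad C:=e_6-\frac2{33}e_1^2e_2\equiv-\frac{t\,(28a^3+55b^2)}{1716}\pmod{t^2}.
\end{equation}
Note that $1716=4\cdot429$.

\section{The integral homology of $\tmf$}\label{sec:4}

The mod $2$ homology of $\tmf$ is the subalgebra
$$H_*(\tmf;\FF_2)=\FF_2[\zeta_1^8,\zeta_2^4,\zeta_3^2,\zeta_4,\zeta_5,\dots]$$
of the dual Steenrod algebra, where the $\zeta_i$ are the conjugates of Milnor's generators \cite{Mat}.

\begin{lemma}\label{lemma:homology}
The image of $H_*(\tmf;\ZZ_2)$ in $H_*(\tmf;\QQ_2)=\QQ_2[a,b]$ is $\ZZ_2[a,b]$.
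\end{lemma}

\begin{proof}
The Bockstein takes $\zeta_{i+1}$ to $\zeta_i^2$ for $i\geq3$, so the Bockstein homology is $\FF_2[\zeta_1^8,\zeta_2^4]$. This is concentrated in even degrees, and the Bockstein spectral sequence collapses. The ring $H_*(\tmf;\ZZ_2)/\text{torsion}$ is therefore polynomial on any two classes of degrees $8$ and $12$ whose reductions modulo $2$ are nonzero.

The map $\ko\to H\ZZ$ sets $t=0$. It carries the class $\rho$ of Proposition \ref{prop:en} to the class in $(H\ZZ\wedge\tmf)^0(Y)$ that corresponds to the homomorphism
$$H_*(Y;\ZZ)\cong H_*(Y^\xi;\ZZ)\longrightarrow H_*(\tmf;\ZZ)$$
induced by $U^{\tmf}$. By \eqref{eq:rho} and \eqref{eq:three}, the images of $[\HP^1\times\HP^1]$ and $[\HP^1\times\HP^2]$ are rationally $\pm a$ and $\pm b$. The generator $\iota$ of $H^0(\tmf;\FF_2)$ pulls back to the mod $2$ Thom class of $\xi$. So the values of $\Sq^8\iota$ and $\Sq^{12}\iota$ on these two images are the coefficients of $u_1u_2$ and $u_1u_2^2$ in the total Stiefel--Whitney class
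$$w(\xi)=\frac{1+u_1+u_2}{(1+u_1)(1+u_2)}=1+\frac{u_1u_2}{(1+u_1)(1+u_2)}.$$
Both coefficients are $1$, so both reductions are nonzero.
\end{proof}

For a string manifold $M$, let $\Lambda$ denote the image of $H^*(M;\ZZ_2)$ in $H^*(M;\QQ_2)$. It is a subring, and its top-degree elements have values in $\ZZ_2$ on $[M]$.

\begin{cor}\label{cor:integral}
The classes $W_{i,l}$ of \eqref{eq:W} lie in $\Lambda$.
\end{cor}

\begin{proof}
By Lemma \ref{lemma:homology}, taking the coefficient of $a^ib^l$ is a homomorphism $H_*(\tmf;\ZZ_2)\to\ZZ_2$. It is represented by a class in $H^*(\tmf;\ZZ_2)$. Pull this class back along the Thom class $U^{\tmf}$ of the normal bundle of $M$ and apply the Thom isomorphism. The result is rationally $W_{i,l}$.
\end{proof}

\section{Operations from $\tmf$ to $\ko$}\label{sec:5}

We need the following analogue of Mahowald's splitting of $\ko\wedge\ko$ \cite{Mah}. Here $B_1(l)$ denotes the $l$th integral Brown--Gitler spectrum, and $B_1(0)$ is the sphere spectrum.

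\begin{thm}[Bailey \cite{Bai}]\label{thm:bailey}
After completion at $2$, the $\ko$-module $\ko\wedge\tmf$ splits as
$$\ko\wedge\tmf\simeq\bigvee_{0\leq l\leq j}\Sigma^{8j+4l}\ko\wedge B_1(l).$$
\end{thm}

We use only the summands with $l=0$. For each $j\geq0$, projection gives a split surjection of $\ko$-modules
$$\theta_j:(\ko\wedge\tmf)_2^\wedge\longrightarrow\Sigma^{8j}\ko_2^\wedge.$$
On rational homotopy it is a $\QQ_2[t]$-linear map $\QQ_2[t,a,b]\to\QQ_2[t]$ that lowers degree by $8j$. In particular it vanishes in degrees below $8j$. For homogeneous $P\in\QQ_2[a,b]$, define numbers $f_j(P)$ and $g_j(P)$ in $\QQ_2$ by
$$\theta_j(P)=f_j(P)\ \text{ if }|P|=8j,\qquad\theta_j(P)=g_j(P)\,t\ \text{ if }|P|=8j+4.$$
Let $y=y_0+ty_1+t^2y_2+\cdots$ be an element of $R$, with $y_i\in\QQ_2[a,b]$. Since $\theta_j$ is a map of spectra,
\begin{align}
\theta_j(y)=f_j(y_0)&\in\ZZ_2&&\text{if }|y|=8j,\label{eq:deg0}\\
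t^{-1}\theta_j(y)=g_j(y_0)+f_j(y_1)&\in2\ZZ_2&&\text{if }|y|=8j+4.\label{eq:deg4}
\end{align}

The splitting is not unique, but these two conditions determine $f_j$ and $g_j$ as precisely as we need. Let $\ev:\QQ_2[a,b]\to\QQ_2$ be evaluation at the point
$$(a_0,b_0)=\left(\frac1{15},\,-\frac2{189}\right).$$
Note that $a_0$ and $b_0/2$ are $2$-adic units.

\begin{prop}\label{prop:leading}
After multiplying $\theta_j$ by a $2$-adic unit, the following hold for homogeneous $P\in\ZZ_2[a,b]$.
\begin{enumerate}[(i)]
\item If $|P|=8j$, then $f_j(P)\equiv\ev(P)\pmod{8\ZZ_2}$.
\item If $|P|=8j+4$, then $g_j(P)\equiv\dfrac1{180}\ev\left(\dfrac{\partial P}{\partial b}\right)\pmod{2\ZZ_2}$.
\end{enumerate}
\end{prop}

\begin{proof}
For any $P\in\ZZ_2[a,b]$, the element $P(e_1,e_2)$ lies in $R$, and \eqref{eq:three} gives
\begin{equation}\label{eq:P}
P(e_1,e_2)\equiv P-\frac t{12}\,a\frac{\partial P}{\partial b}\pmod{t^2}.
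\end{equation}
By \eqref{eq:deg0}, $f_j$ therefore takes values in $\ZZ_2$ on the degree $8j$ part of $\ZZ_2[a,b]$.

Let $Q$ be a monomial in $a$ and $b$ of degree $8j-24$. The element $y=C\cdot Q(e_1,e_2)$ of $R$ has degree $8j+4$, and
$$y_0=0,\qquad y_1=-\frac{(28a^3+55b^2)Q}{1716}.$$
By \eqref{eq:deg4}, $f_j((28a^3+55b^2)Q)$ is divisible by $8$. That is,
\begin{equation}\label{eq:mod8}
f_j(b^2Q)\equiv4f_j(a^3Q)\pmod8.
\end{equation}
Every monomial of degree $8j$ has the form $a^{j-3l}b^{2l}$. So a $\ZZ_2$-valued functional that satisfies \eqref{eq:mod8} is determined modulo $8$ by its value on $a^j$, and it is even on all the other monomials.

Because $\theta_j$ is split surjective, there is a $y\in R$ of degree $8j$ with $f_j(y_0)=1$. Here $y_0$ is the image of $y$ in the homology of $\tmf$, so $y_0\in\ZZ_2[a,b]$ by Lemma \ref{lemma:homology}. It follows that $f_j(a^j)$ is a unit. Rescale $\theta_j$ so that $f_j(a^j)=a_0^j$. The functional $\ev$ also satisfies \eqref{eq:mod8}, since $b_0^2\equiv4\equiv4a_0^3\pmod8$. This proves (i).

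For (ii), apply \eqref{eq:deg4} to the element \eqref{eq:P}. Using (i) and the fact that $8/12\in2\ZZ_2$, we obtain
$$g_j(P)\equiv\frac1{12}f_j\left(a\frac{\partial P}{\partial b}\right)\equiv\frac{a_0}{12}\ev\left(\frac{\partial P}{\partial b}\right)\pmod{2\ZZ_2}.$$
Finally, $a_0/12=1/180$.
\end{proof}

From now on the $\theta_j$ are normalized as in Proposition \ref{prop:leading}.

\section{The signature in dimensions $16k+12$}\label{sec:6}

Let $M$ be a string manifold of dimension $16k+12$. Write $\langle x\rangle$ for the value on $[M]$ of the top-degree part of a class $x$, and $x_d$ for the component of $x$ in cohomological degree $d$. Define
$$\Theta=\ev(W)=\sum W_{i,l}\,a_0^ib_0^l,\qquad\Theta'=\ev\left(\frac{\partial W}{\partial b}\right)=\sum l\,W_{i,l}\,a_0^ib_0^{l-1}.$$
Both lie in $\Lambda$ by Corollary \ref{cor:integral}. By Lemma \ref{lemma:nodal} of the appendix, $\ev(\sigma(z))=e^{-z^2/6}\sinh z$. The exponential factor contributes nothing because $p_1(M)=0$, and so
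\begin{equation}\label{eq:theta}
\Theta=\prod\frac{z_i}{\sinh z_i}.
\end{equation}

\begin{lemma}\label{lemma:pair}
If $i+j=2k+1$, then $\langle\Theta_{8i}\Theta'_{8j+4}+\Theta_{8j}\Theta'_{8i+4}\rangle\in8\ZZ_2$.
\end{lemma}

\begin{proof}
Let $\nu$ be the stable normal bundle of $M$, taken to have virtual rank $0$. The composite
$$M^\nu\xrightarrow{\;U^{\tmf}\;}\tmf\longrightarrow(\ko\wedge\tmf)_2^\wedge\xrightarrow{\;\theta_j\;}\Sigma^{8j}\ko_2^\wedge$$
equals $\kappa_jU^{\ko}$ for a unique class $\kappa_j\in(\ko_2^\wedge)^{8j}(M)$. Taking characters gives
$$\Ahat_t\ch(\kappa_j)=\theta_j(W)=F_j+G_jt+(\text{terms of cohomological degree at least }8j+8),$$
where $F_j=f_j(W_{8j})$ and $G_j=g_j(W_{8j+4})$. Here $f_j$ and $g_j$ are applied to the monomials in $a$ and $b$. The classes $F_j$ and $G_j$ have degrees $8j$ and $8j+4$.

The product $\kappa_i\kappa_j$ has degree $16k+8$, so \eqref{eq:index} applies to it. The class $\Ahat_t$ has no component of degree $4$, since $p_1(M)=0$. We conclude that
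$$\langle F_iG_j+F_jG_i\rangle\in2\ZZ_2.$$
By Proposition \ref{prop:leading} and Corollary \ref{cor:integral},
$$F_j\equiv\Theta_{8j}\pmod{8\Lambda},\qquad G_j\equiv\frac1{180}\Theta'_{8j+4}\pmod{2\Lambda}.$$
As $8/180\in2\ZZ_2$, it follows that $F_iG_j\equiv\frac1{180}\Theta_{8i}\Theta'_{8j+4}\pmod{2\Lambda}$, and likewise with $i$ and $j$ exchanged. Thus the number in the statement lies in $360\ZZ_2=8\ZZ_2$.
\end{proof}

\begin{lemma}\label{lemma:square}
$\langle\Theta^2\rangle\in32\ZZ_2$.
\end{lemma}

\begin{proof}
The solutions of $i+j=2k+1$ fall into pairs $\{(i,j),(j,i)\}$, and none has $i=j$. Summing Lemma \ref{lemma:pair} over these pairs shows that
$$S:=\sum_{i+j=2k+1}\langle\Theta_{8i}\Theta'_{8j+4}\rangle\in8\ZZ_2.$$
Only odd powers of $b$ occur in $W_{8j+4}$. For odd $l$, the number $(l-1)b_0^l$ is divisible by $16$. Hence
$$\Theta_{8j+4}\equiv b_0\Theta'_{8j+4}\pmod{16\Lambda}.$$
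Therefore
$$\langle\Theta^2\rangle=2\sum_{i+j=2k+1}\langle\Theta_{8i}\Theta_{8j+4}\rangle\equiv2b_0S\equiv0\pmod{32\ZZ_2}.\qedhere$$
\end{proof}

\begin{thm}\label{thm:32}
The signature of a string manifold of dimension $16k+12$ is divisible by $32$.
\end{thm}

\begin{proof}
We have
$$\frac z{\tanh z}=\left(\frac z{\sinh z}\right)^2\frac{\sinh2z}{2z}.$$
Let $\Psi=\Theta^{-1}\in\Lambda$. By \eqref{eq:theta} and the Hirzebruch signature theorem,
$$\sign(M)=\Big\langle\Theta^2\sum_{r\geq0}4^r\Psi_{4r}\Big\rangle.$$
The class $\Psi_4$ is a multiple of $p_1(M)$, so it vanishes. The terms with $r\geq3$ are divisible by $64$. Thus
$$\sign(M)\equiv\langle\Theta^2\rangle+16\,\langle\Psi_8\cdot(\Theta^2)_{16k+4}\rangle\pmod{64\ZZ_2}.$$
Since $16k+4$ is not divisible by $8$, the class $(\Theta^2)_{16k+4}=2\sum_{i+j=2k}\Theta_{8i}\Theta_{8j+4}$ lies in $2\Lambda$. The theorem now follows from Lemma \ref{lemma:square}.
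\end{proof}

\begin{remark}
The hypothesis $\lambda(M)=0$ enters through the $\tmf$ Thom class. We do not know whether Theorem \ref{thm:32} holds for spin manifolds under the weaker hypothesis $w_4(M)=0$.
\end{remark}

\section{Cayley plane bundles}\label{sec:7}

We turn to examples. The Cayley plane is the homogeneous space $\OP^2=F_4/\Spin(9)$. Bundles with this fiber were used to construct string $24$-manifolds by Mahowald and Hopkins \cite{MH}, and they are studied systematically in \cite{McT}.

Since $\OP^2$ is $7$-connected, the map $H^4(BF_4;\ZZ)\to H^4(B\Spin(9);\ZZ)$ is an isomorphism. So a principal $F_4$-bundle $P$ has a characteristic class $\lambda(P)$ of degree $4$, which agrees with the usual class when $P$ is induced from a $\Spin(9)$-bundle.

\begin{lemma}\label{lemma:cayley}
Let $N$ be a closed spin manifold, and let $P\to N$ be a principal $F_4$-bundle with $\lambda(N)=-2\lambda(P)$. Then $E=P/\Spin(9)$ is a string manifold of dimension $\dim N+16$. With a suitable orientation, $\sign(E)=\sign(N)$.
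\end{lemma}

\begin{proof}
Let $\pi:E\to N$ be the projection. The vertical tangent bundle is associated to the $\Spin(9)$-bundle $P\to E$ by the $16$-dimensional spin representation. This representation has the eight roots $\frac12(z_1\pm z_2\pm z_3\pm z_4)$, whose squares sum to $2\sum z_i^2$. As $H^4(B\Spin(9);\ZZ)$ is torsion free, its class $\lambda$ is twice that of the vector representation. Therefore $E$ is spin and
$$\lambda(E)=\pi^*(\lambda(N)+2\lambda(P))=0.$$
The group $F_4$ is connected, so the signature is multiplicative \cite{CHS}. Finally, $\sign(\OP^2)=1$.
\end{proof}

\begin{prop}\label{prop:examples}
There are string manifolds of dimensions $20$, $24$ and $28$ with signatures $16$, $8$ and $32$, respectively.
\end{prop}

\begin{proof}
We have $\pi_3F_4=\ZZ$, and $\pi_iF_4=0$ for $i<3$ and for $4\leq i\leq7$ \cite{Mim}. So if $\dim N\leq8$, every class in $H^4(N;\ZZ)$ has the form $\lambda(P)$. In this range Lemma \ref{lemma:cayley} applies whenever $\lambda(N)$ is divisible by $2$.

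A K3 surface has signature $-16$, and $\lambda$ is $-24$ times the generator of its top cohomology. This gives the example in dimension $20$.

For dimension $24$ we follow \cite{MH, HH}. Plumb eight $4$-disk bundles over $S^4$, each with Euler number $2$, according to the $E_8$ diagram. The class $\lambda$ of each bundle may be chosen to be any even integer. We can therefore arrange that the plumbing has $\lambda=2x$, where $x$ is a vector of square $2$ in the $E_8$ lattice. The boundary is a homotopy $7$-sphere. Its Eells--Kuiper invariant \cite{EK} is
$$\frac{\lambda^2-\sign}{224}=\frac{8-8}{224}=0,$$
so it is the standard sphere. Attaching a disk gives a closed spin $8$-manifold of signature $8$ with $\lambda$ divisible by $2$, as required.

For dimension $28$, let $N_1\subset\CP^8$ be a smooth intersection of a quadric and a cubic, and let $N_2\subset\CP^7$ be a smooth quartic. Both have real dimension $12$. If $x$ is the hyperplane class, then both have $c_1=4x$, so they are spin. Their fourth cohomology groups are torsion free by the Lefschetz theorem, and
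$$p_1(N_1)=(9-4-9)x^2=-4x^2,\qquad p_1(N_2)=(8-16)x^2=-8x^2.$$
So $\lambda(N_r)=-2rx^2$ for $r=1,2$. The underlying real bundle of $\mathcal O(1)\oplus\mathcal O(-1)$ is spin, with rank $4$ and $\lambda=x^2$. Adding a trivial bundle to $r$ copies of it gives a $\Spin(9)$-bundle over $N_r$, and Lemma \ref{lemma:cayley} applies to the induced $F_4$-bundle.

The signature of a complete intersection of degrees $d_1,\dots,d_q$ in $\CP^m$ is the residue at $z=0$ of $(\tanh z)^{-m-1}\prod\tanh(d_iz)\,dz$. Change variable to $\tanh z$ and put $w=\tanh^2z$. Then $\sign(N_1)$ and $\sign(N_2)$ are the coefficients of $w^3$ in
\begin{align*}
\frac{2(3+w)}{(1+3w)(1-w^2)}&=6-16w+54w^2-160w^3+\cdots,\\
\frac{4(1+w)}{(1-w)(1+6w+w^2)}&=4-16w+100w^2-576w^3+\cdots.
\end{align*}
Thus $s(28)$ divides $11\cdot160-3\cdot576=32$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M$ be a string manifold. In dimension $4$ we have $\sign(M)=p_1/3=0$. In dimensions $8$ and $12$, the vanishing of $p_1$ gives
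$$\sign(M)=\frac{7p_2}{45}=-224\,\Ahat(M)\qquad\text{and}\qquad\sign(M)=\frac{62p_3}{945}=-3968\,\Ahat(M),$$
respectively. The $\Ahat$-genus is an integer, and it is even in dimension $12$. So $s(8)$ and $s(12)$ are divisible by $224$ and $7936$. These values are the signatures of almost parallelizable manifolds, because the groups $bP_8$ and $bP_{12}$ have orders $28$ and $992$ \cite{KM}. Such manifolds are string.

Now let $k\geq1$. The power $(\OP^2)^k$ has signature $1$, so $s(16k)=1$. Multiplying the manifolds of Proposition \ref{prop:examples} by $(\OP^2)^{k-1}$ shows that $s(16k+4)$, $s(16k+8)$ and $s(16k+12)$ divide $16$, $8$ and $32$.

Conversely, $16$ divides $s(16k+4)$ by Ochanine's theorem \cite{Och}, and $32$ divides $s(16k+12)$ by Theorem \ref{thm:32}. In dimension $16k+8$ the Wu class of degree $8k+4$ vanishes, since $w_1=w_2=w_4=0$ \cite{Hoe}. The intersection form is then even and unimodular, so its signature is divisible by $8$.
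\end{proof}

\section{Highly connected manifolds}\label{sec:8}

Theorem \ref{thm:main} can be stated without mentioning string structures.

\begin{cor}\label{cor:connected}
Let $n\geq16$ and $4\leq c\leq7$. The signatures of closed smooth oriented $c$-connected $n$-manifolds are exactly the multiples of $s(n)$.
\end{cor}

\begin{proof}
A $4$-connected manifold is spin and has $H^4(M;\ZZ)=0$, so it is string. In the other direction, $B\mathrm{String}$ is $7$-connected. By surgery below the middle dimension \cite{Kre}, every string manifold of dimension at least $16$ is bordant to a $7$-connected one.
\end{proof}

Recall that $bP_{4m}$, for $m\geq2$, is the cyclic group of homotopy $(4m-1)$-spheres that bound parallelizable manifolds. The sphere bounding a parallelizable manifold of signature $8r$ is $r$ times a generator \cite{KM}.

\begin{cor}\label{cor:inertia}
Let $M$ be a closed smooth oriented $4$-connected manifold of dimension $16k+11$, and let $\Sigma\in bP_{16k+12}$. If there is an orientation-preserving diffeomorphism $M\#\Sigma\cong M$, then $\Sigma$ is divisible by $4$ in $bP_{16k+12}$.
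\end{cor}

\begin{proof}
Write $\Sigma=\partial P$, where $P$ is parallelizable and $(8k+5)$-connected. The boundary connected sum of $M\times[0,1]$ with $P$ is a $4$-connected bordism from $M$ to $M\#\Sigma$. Glue its two ends by the diffeomorphism to get a closed oriented manifold $Z$. By the Mayer--Vietoris sequence, the cohomology of $Z$ with any constant coefficients vanishes in degrees $2$, $3$ and $4$. So $Z$ is a string manifold. Novikov additivity gives $\sign(Z)=\sign(P)$, and this is divisible by $32$ by Theorem \ref{thm:32}.
\end{proof}

\section{Appendix}\label{sec:9}

Here we collect the power series identities used above. We start from the classical facts about the Weierstrass functions \cite[Chapter XX]{WW}. The addition formula for $\sigma$, and its elementary analogue for $\sigma_0$, are
\begin{equation}\label{eq:add}
\begin{aligned}
\frac{\sigma(x+y)\sigma(x-y)}{\sigma(x)^2\sigma(y)^2}&=\wp(y)-\wp(x),\\
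\frac{\sigma_0(x+y)\sigma_0(x-y)}{\sigma_0(x)^2\sigma_0(y)^2}&=\frac1{\sigma_0(y)^2}-\frac1{\sigma_0(x)^2}.
\end{aligned}
\end{equation}
Write $\wp(z)=z^{-2}+\sum_{n\geq1}\gamma_nz^{2n}$, so that $\gamma_1=a$ and $\gamma_2=b$. The differential equation $\wp''=6\wp^2-10a$ is equivalent to the recursion
$$\gamma_n=\frac3{(2n+3)(n-2)}\sum_{i=1}^{n-2}\gamma_i\gamma_{n-1-i}\qquad(n\geq3).$$
It gives
\begin{equation}\label{eq:gamma}
\gamma_3=\frac{a^2}3,\qquad\gamma_4=\frac{3ab}{11},\qquad\gamma_5=\frac{2a^3+3b^2}{39},\qquad\gamma_6=\frac{2a^2b}{33}.
\end{equation}

\begin{lemma}\label{lemma:series}
The congruences \eqref{eq:three} hold.
\end{lemma}

\begin{proof}
Work modulo $t^2$. From $u\equiv z^2+tz^4/12$ we get
$$z^{-2}\equiv\frac1u+\frac t{12},\qquad z^{2n}\equiv u^n-\frac{nt}{12}u^{n+1}.$$
Hence $e_1\equiv\gamma_1$, and $e_n\equiv\gamma_n-\frac{(n-1)t}{12}\gamma_{n-1}$ for $n\geq2$. This gives the formulas for $e_1$ and $e_2$. By \eqref{eq:gamma},
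$$e_6\equiv\frac{2a^2b}{33}-\frac{5t\,(2a^3+3b^2)}{468},\qquad\frac2{33}e_1^2e_2\equiv\frac{2a^2b}{33}-\frac{ta^3}{198}.$$
The difference is
$$-t\left(\frac{7a^3}{429}+\frac{5b^2}{156}\right)=-\frac{t\,(28a^3+55b^2)}{1716}.\qedhere$$
\end{proof}

\begin{lemma}\label{lemma:nodal}
At $(a,b)=(1/15,-2/189)$ we have $\sigma(z)=e^{-z^2/6}\sinh z$.
\end{lemma}

\begin{proof}
The function
$$h(z)=\frac1{\sinh^2z}+\frac13=z^{-2}+\frac{z^2}{15}-\frac{2z^4}{189}+\cdots$$
satisfies $h''=6h^2-2/3$. Its coefficients therefore obey the recursion above, and $h$ is the value of $\wp$ at the given point. Now $e^{-z^2/6}\sinh z$ is an odd series with leading term $z$, and the second derivative of its logarithm is $-h$. These properties characterize $\sigma$.
\end{proof}

\end{document}
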